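\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\C}{\mathcal C}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\wid}{\operatorname{width}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\rad}[1]{\langle\omega,#1\rangle}
\allowdisplaybreaks[1]

\title[Grothendieck's theorem for $C^1(\T^2)$]{Lipschitz truncation and
Grothendieck's theorem for smooth functions of two variables}
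\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Grothendieck's theorem for \(C^1(\T^2)\). Every bounded operator from this space into \(L^1\), or into any space of cotype \(2\), is absolutely \(2\)-summing, and every bounded bilinear form on it is continuous for a pair of weighted \(W^{1,2}\) norms. Dually, every bounded operator into a Hilbert space from the quotient of \(L^1(\T^2;\R^2)\) by the gradients, or from the Lipschitz-free space over a subset of the plane, is absolutely \(1\)-summing. These are the counterparts of Bourgain's theorems on the disc algebra and \(L^1/H^1\). They follow from a Lipschitz truncation theorem that refers to no measure on the plane. If the coefficients of a Rademacher series form a \(1\)-Lipschitz map from \(\R^2\) to \(\ell^2\), then the series is the sum of a \(\lambda\)-Lipschitz function and a remainder whose difference quotients all have root mean square \(O(1/\lambda)\).
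\end{abstract}

\maketitle

\section{Introduction}

The gradients of functions in \(W^{1,1}(\T^2)\) form a closed translation-invariant subspace of \(L^1(\T^2;\R^2)\), much as the Hardy space \(H^1\) does in \(L^1(\T)\). Neither subspace satisfies Grothendieck's theorem. For \(H^1\) this is shown by the Paley projection, and for the Sobolev space by Kislyakov's analysis of the embedding into \(L^2\) \cite{K75}. Bourgain \cite{B84} discovered that the quotient \(L^1/H^1\) does satisfy it, and that the disc algebra obeys Grothendieck's inequality.

Recent work on the Sobolev side concerns the subspace. Pham \cite{Ph1} determined which martingale models of \(W^{1,1}\) have the Dunford--Pettis property, and used Lipschitz truncation to show that complemented reflexive subspaces of \(W^{1,1}(\T^n)\) are Hilbertian. By \cite{Ph2}, infinite-dimensional ones exist exactly when \(n\ge4\).

Does the quotient by the Sobolev space satisfy Grothendieck's theorem? Does \(C^1(\T^2)\) obey Grothendieck's inequality? Both answers are positive. Classical Lipschitz truncation does not suffice here, because its error is small only with respect to Lebesgue measure, whereas an operator on \(C^1\) may be governed by any measure. We construct a truncation whose error is small on average at every point.

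\subsection{Grothendieck's theorem}

All spaces are real. An operator \(A:Z\to E\) is \emph{absolutely \(p\)-summing} if
\[
 \sum_i\norm{Az_i}^p\le C^p\sup_{z^*\in B_{Z^*}}\sum_i\abs{z^*(z_i)}^p
\]
for all finite families \((z_i)\). The least \(C\) is denoted by \(\pi_p(A)\). A space \(E\) has \emph{cotype \(2\)} if \(\sum_i\norm{y_i}^2\le C_2(E)^2\,\E\norm{\sum_i\omega_iy_i}^2\) for all finite families, where the \(\omega_i\) are independent signs. Hilbert spaces and \(L^1\) are examples.

Grothendieck's theorem says that bounded operators from \(L^1\) to a Hilbert space are \(1\)-summing. In the dual form, due in this generality to Maurey, bounded operators from \(C(K)\) to a space of cotype \(2\) are \(2\)-summing. See \cite{DJT} for these facts and for Pietsch's domination theorem. They cannot be transferred to our spaces by an isomorphism. Indeed, \(C^1(\T^2)\) is not a quotient of a \(C(K)\) space \cite{K75}, and the Lipschitz-free space over the plane does not embed into \(L^1\) \cite{NS}.

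\section{The spaces and the truncation property}

We give \(C^1(\T^2)\) and \(W^{1,\infty}(\T^2)\) the norm \(\max(\sup\abs z,\sup\abs{\nabla z})\). For a pointed set \(M\subset\R^2\), let \(\Lip_0(M)\) be the space of Lipschitz functions vanishing at the base point, and let \(\F(M)\) be its canonical predual, the Lipschitz-free space. Write
\[
 L^1/W^{1,1}=L^1(\T^2;\R^2)/\{\nabla u:u\in W^{1,1}(\T^2)\}.
\]

Let \(\Omega=\{-1,1\}^N\), with the uniform probability and expectation \(\E\). The symbol \(\norm\cdot_p\) always denotes the norm of \(L^p(\Omega)\). For \(e\in\R^N\) we have \(\norm{\rad e}_2=\abs e\) and \(\norm{\rad e}_4^4\le3\abs e^4\). Implicit constants are absolute unless a subscript is shown. In particular, they do not depend on \(N\).

\begin{definition}
A Banach space \(Z\) has the \emph{truncation property} with constant \(K\) if the following holds. Whenever \(z_1,\dots,z_N\in Z\) satisfy \(\sum_iz^*(z_i)^2\le1\) for all \(z^*\in B_{Z^*}\), and \(\lambda>0\), there is a decomposition
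\[
 \sum_i\omega_iz_i=U(\omega)+r(\omega),\qquad
 \max_\omega\norm{U(\omega)}\le\lambda,\qquad
 \sup_{z^*\in B_{Z^*}}\norm{z^*(r)}_2\le K/\lambda .
\]
\end{definition}

For \(Z=\R\) or a space of continuous functions, one cuts the values at the levels \(\pm\lambda\). Cutting a gradient in this way does not give a gradient. Nevertheless \(\Lip_0(\R^2)\) has the property.

\begin{theorem}
\label{thm:trunc}
Let \(f:\R^2\to\R^N\) be \(1\)-Lipschitz and let \(\lambda>0\). Then \(\rad f=U+r\), where \(U,r:\R^2\to\R^\Omega\) satisfy
\[
 \norm{U(x)-U(y)}_\infty\le\lambda\abs{x-y},\qquad
 \norm{r(x)-r(y)}_2\le\frac C\lambda\abs{x-y}
\]
for all \(x,y\in\R^2\). The constant \(C\) is absolute.
\end{theorem}

\subsection{Main results}

\begin{enumerate}
\item \textbf{Operators on \(C^1\).} Every bounded operator from \(C^1(\T^2)\) into a space of cotype \(2\) is \(2\)-summing. Bounded bilinear forms on \(C^1(\T^2)\) satisfy Grothendieck's inequality (Theorem~\ref{thm:GT}).
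\item \textbf{The quotient.} Every bounded operator from \(L^1/W^{1,1}\), \(C^1(\T^2)^*\) or \(\F(M)\), \(M\subset\R^2\), into a Hilbert space is \(1\)-summing (Theorem~\ref{thm:GT}).
\item \textbf{Complemented subspaces.} An operator between Hilbert spaces that factors through one of these spaces is Hilbert--Schmidt (Corollary~\ref{cor:HS}).
\end{enumerate}

Section~\ref{sec:summing} derives these statements from Theorem~\ref{thm:trunc}. Sections~\ref{sec:convex}--\ref{sec:curves} construct a truncation that is accurate, in the mean, along all Lipschitz graphs over one axis. Section~\ref{sec:width} removes the exceptional set.

\section{Absolutely summing operators and complemented subspaces}
\label{sec:summing}

The first step is an extrapolation argument of the kind used for the disc algebra \cite{B84,K91,Pi}.

\begin{proposition}
\label{prop:abstract}
Let \(Z\) have the truncation property with constant \(K\).
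\begin{enumerate}
\item If \(A:Z\to E\) has finite rank, then \(\pi_2(A)\le4KC_2(E)^2\norm A\).
\item If \(A\) is a bounded operator from \(Z^*\) to a Hilbert space, then \(\pi_1(A)\lesssim K\norm A\).
\item \(C_2(Z^*)\le4K\).
\end{enumerate}
\end{proposition}

\begin{proof}
For \((z_i)\) as in the definition,
\[
 \Bigl(\sum_i\norm{Az_i}^2\Bigr)^{1/2}
 \le C_2(E)\bigl(\E\norm{AU+Ar}^2\bigr)^{1/2}
 \le C_2(E)\Bigl(\lambda\norm A+\frac K\lambda\pi_2(A)\Bigr).
\]
Since \(\pi_2(A)<\infty\), the choice \(\lambda=2KC_2(E)\) gives (1).

For (2), fix \(z_1^*,\dots,z_m^*\in Z^*\) and let \(S=(z_j^*):Z\to\ell^1_m\). We must bound \(\sum_j\abs{Az_j^*}\) in terms of \(\norm S\). We may assume that \(\norm A<1\) and that the target is \(\R^N\). By local reflexivity, \(Az_j^*=(z_j^*(z_i))_i\) for some family \((z_i)\) as in the definition. Khintchine's inequality and (1) give
\[
 \sum_j\abs{Az_j^*}\lesssim\E\Bigl\lVert S\sum_i\omega_iz_i\Bigr\rVert\le\pi_2(S)\lesssim K\norm S .
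\]

For (3), fix \(z_1^*,\dots,z_N^*\), and let \(\beta\) be the supremum of \(\sum_iz_i^*(z_i)\) over the families in the definition. Then \(\beta^2\ge\sum_i\norm{z_i^*}^2\). Write \(z_i=\E\omega_iU+\E\omega_ir\). By Bessel's inequality, the vectors \((\lambda/K)\E\omega_ir\) again form such a family. Hence \(\beta\le\lambda\E\norm{\sum_i\omega_iz_i^*}+K\beta/\lambda\), and we take \(\lambda=2K\).
\end{proof}

\begin{theorem}
\label{thm:GT}
The following assertions hold with absolute constants.
\begin{enumerate}
\item Every bounded \(A:C^1(\T^2)\to E\) satisfies \(\pi_2(A)\lesssim C_2(E)^2\norm A\).
\item For every bounded bilinear form \(\mathcal B\) on \(C^1(\T^2)\) there are probability measures \(\mu_1,\mu_2\) on \(\T^2\) such that
\[
 \abs{\mathcal B(u_1,u_2)}\lesssim\norm{\mathcal B}
 \prod_{j=1}^2\Bigl(\int\bigl(u_j^2+\abs{\nabla u_j}^2\bigr)\,d\mu_j\Bigr)^{1/2}.
\]
\item Every bounded operator \(A\) from \(L^1/W^{1,1}\), \(C^1(\T^2)^*\) or \(\F(M)\), \(M\subset\R^2\), into a Hilbert space satisfies \(\pi_1(A)\lesssim\norm A\).
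\end{enumerate}
\end{theorem}

\begin{proof}
Kirszbraun's extension theorem and Theorem~\ref{thm:trunc} give the truncation property for \(\Lip_0(M)\).

In \(W^{1,\infty}(\T^2)\), a family as in the definition is a periodic \(1\)-Lipschitz map \(f\) with \(\abs f\le1\). Apply Theorem~\ref{thm:trunc}, and adjust constants so that \(U(0)\) is \(\rad{f(0)}\) cut at \(\pm\lambda\). Multiply \(U\) and \(r\) by a smooth compactly supported function whose integer translates sum to one, and periodize. After a change of \(\lambda\) by a constant factor, this is the truncation property. If \(f\) is \(C^1\), replace \(U\) by a mollification \(U*\chi\). The remainder becomes \(r*\chi+\rad{f-f*\chi}\), and its last term can be made arbitrarily small in \(C^1\). Thus \(C^1(\T^2)\) has the property too.

The dual of \(L^1/W^{1,1}\) consists of the bounded divergence-free fields. These are sums of constants and rotated gradients, so this dual is isomorphic to \(\R\oplus W^{1,\infty}(\T^2)\) and has the property. An operator into a Hilbert space extends to the bidual, so (3) follows from Proposition~\ref{prop:abstract}.

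For (1), compose \(A\) with Fej\'er means and pass to the limit. For (2), apply (1) with \(E=C^1(\T^2)^*\). A \(2\)-summing operator factors through a Hilbert space, so \(\mathcal B(u_1,u_2)=\langle A_1u_1,A_2u_2\rangle\) with \(\norm{A_1}\norm{A_2}\lesssim\norm{\mathcal B}\). Apply (1) to \(A_1\) and \(A_2\), and then Pietsch's theorem for the embedding \(u\mapsto(u,\partial_1u,\partial_2u)\).
\end{proof}

\begin{corollary}
\label{cor:HS}
Let \(X\) be \(C^1(\T^2)\) or one of the spaces in Theorem~\textup{\ref{thm:GT}(3)}. If \(S:\ell^2\to X\) and \(A:X\to\ell^2\) are bounded, then \(\norm{AS}_{\mathrm{HS}}\lesssim\norm A\norm S\). In particular, a factorization of the identity of \(\ell^2_n\) through \(X\) has \(\norm A\norm S\gtrsim\sqrt n\).
\end{corollary}

\begin{proof}
We have \(\norm{AS}_{\mathrm{HS}}=\pi_2(AS)\le\pi_2(A)\norm S\) and \(\pi_2\le\pi_1\).
\end{proof}

\section{An invariant convex set}
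\label{sec:convex}

We shall truncate slopes one scale at a time. The accumulated error must stay bounded in \(L^\infty(\Omega)\) and small in \(L^2(\Omega)\), however many scales there are. As in Uchiyama's construction \cite{U}, we arrange that a constraint is preserved exactly at each step.

Fix \(0<\epsilon\le1\) for the rest of the paper. Let \(T:\R\to[-\tau,\tau]\) be smooth and compactly supported, with \(T(x)=x\) near zero, and let \(\rho=A_0\epsilon^4\). Here \(\tau\) is a small absolute constant, and \(A_0\) is a large one chosen after \(T\). Put
\[
 \psi(u)=\frac{u^2}{1-u^2},\quad a(u)=4u^3,\quad b(u)=(1-u^2)^3,\quad
 v(u)=\frac{u(1-u^2)}{1+3u^2}.
\]
On \((-1,1)\) we have \(\psi'=2u(1-u^2)^{-2}\) and \(\psi''=(2+6u^2)(1-u^2)^{-3}\), whence
\begin{equation}
\label{eq:identities}
 a'=-\psi'b',\qquad \psi''v=\psi',\qquad \psi'v-\frac\psi2=\frac{3u^2}{2(1+3u^2)} .
\end{equation}
Let \(B\) be the closed unit ball of \(\R^N\), and let
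\[
 \C=\{w\in\R^\Omega:\norm w_\infty<1,\ \E\psi(w)\le\rho\}.
\]
This set is compact and convex. Define smooth functions of \((e,w)\in\R^N\times\R^\Omega\) by
\begin{gather*}
 x(e)=\epsilon\rad e,\qquad \kappa(e)=\frac{2-\abs e^2}8,\\
 c(e,w)=\E\bigl[T(x(e))a(w)\bigr],\qquad
 \Delta(w)=\frac\rho2+\E\frac{3w^2}{2(1+3w^2)},\\
 \Xi(e,w)=T(x(e))b(w)+\frac{c(e,w)}{\Delta(w)}v(w),\qquad
 Y(e,w)=\Xi(e,w)-\kappa(e)w-x(e).
\end{gather*}
On \(B\times\C\) we have \(\frac18\le\kappa\le\frac14\), \(\E w^4\le\E w^2\le\rho\), \(\abs c\le4\tau\rho\) and \(\Delta\ge\rho/2\). Also \(Y(e,0)=0\) for \(e\) in a neighborhood of zero, which may depend on \(N\).

\begin{lemma}[Invariance]
\label{lem:invariance}
Let \(w\in\C\) and \((e_j,w_j)\in B\times\C\). Let \(p_j\ge0\), \(\sum_jp_j\le1\), and \(e=\sum_jp_je_j\). Then
\[
 w+Y(e,w)-\sum_jp_jY(e_j,w_j)\in\C .
\]
\end{lemma}

\begin{proof}
By adding the pair \((0,0)\) we may assume \(\sum_jp_j=1\). Fix \(z\in\partial\C\), so that \(\E\psi(z)=\rho\), and put \(\ell(y)=\E[\psi'(z)y]\). The set \(\C\) is the intersection of the half-spaces \(\{\ell\le\ell(z)\}\) obtained in this way. For \(w\in\C\), let
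\[
 D=\psi(w)-\psi(z)-\psi'(z)(w-z)\ge0,\qquad
 \delta(w)=\ell(z-w)=\bigl(\rho-\E\psi(w)\bigr)+\E D .
\]
Both terms of \(\delta(w)\) are nonnegative. By \eqref{eq:identities}, pointwise on \(\Omega\),
\begin{align*}
 \psi'(z)\bigl(b(w)-b(z)\bigr)+a(w)-a(z)
   &=\int_z^w\bigl(\psi'(z)-\psi'(u)\bigr)b'(u)\,du,\\
 \bigl(\psi'(z)-\psi'(w)\bigr)v(w)-\psi(z)+\psi(w)
   &=\int_w^z\psi''(u)\bigl(v(w)-v(u)\bigr)\,du .
\end{align*}
Both right sides are \(O(D)\), since \(b'\) and \(v'\) are bounded on \([-1,1]\). Moreover \(\Delta(w)=\E[\psi'(w)v(w)]+\frac12(\rho-\E\psi(w))\). Hence, for every \(e\in B\),
\begin{align*}
 \ell\bigl(T(x(e))(b(w)-b(z))\bigr)&=c(e,z)-c(e,w)+O(\tau\delta(w)),\\
 \ell(v(w))&=\Delta(w)+O(\delta(w)),
\end{align*}
with constants independent of \(T\) and \(A_0\). In particular \(\ell(v(z))=\Delta(z)\). Put \(h(e)=\ell(\Xi(e,z))\). Since \(\abs{c/\Delta}\le8\tau\), for small \(\tau\) we obtain
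\[
 \abs{\ell(\Xi(e,w))-h(e)}\le\tfrac18\delta(w)\qquad\text{on }B\times\C .
\]
As \(\kappa\) and \(1-\kappa\) are at least \(\frac18\), it follows that
\begin{align*}
 \ell\bigl((1-\kappa(e))w+\Xi(e,w)\bigr)&\le(1-\kappa(e))\ell(z)+h(e),\\
 \ell\bigl(\kappa(e_j)w_j-\Xi(e_j,w_j)\bigr)&\le\kappa(e_j)\ell(z)-h(e_j).
\end{align*}
The linear terms \(x(\cdot)\) cancel in the expression of the lemma. With \(V=\sum_jp_j\abs{e_j-e}^2\), the value of \(\ell\) on that expression is therefore at most
\[
 \ell(z)-\tfrac18V\ell(z)+h(e)-\sum_jp_jh(e_j).
\]
Now \(\ell(z)\ge\E\psi(z)=\rho\), and \(h(e)=\E[T(x(e))(2z+2z^3)]\). By Cauchy--Schwarz, the Hessian of \(h\) has norm at most \(4\sqrt3\sup\abs{T''}\,\epsilon^2\rho^{1/2}\). This is at most \(\rho/4\) when \(A_0\) is large. Taylor's formula then gives \(h(e)-\sum_jp_jh(e_j)\le\rho V/8\), which completes the proof.
\end{proof}

Write \(\norm u_*=\rho^{-1/2}\norm u_2+\rho^{-1/4}\norm u_4\). Then \(\norm w_*\le2\) on \(\C\), and \(\norm u_2\lesssim\epsilon^2\norm u_*\).

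\begin{lemma}
\label{lem:bounds}
The following estimates hold on \(B\times\C\).
\begin{enumerate}
\item \(\norm{x(e)+w+Y}_\infty\le2\), \(\norm Y_*\lesssim1\), and \(\norm{\partial_eY[\xi]}_*\lesssim\abs\xi\).
\item \(\norm{\partial_wY}\le\frac5{16}\) and \(\norm{I+\partial_wY}\le\frac{15}{16}\), for each of the norms \(\norm\cdot_2\) and \(\norm\cdot_*\).
\item The second derivative of \(Y\) in a direction \((\xi,u)\) has \(L^2(\Omega)\) norm \(\lesssim\epsilon^2(\abs\xi+\norm u_*)^2\).
\end{enumerate}
\end{lemma}

\begin{proof}
The first bound follows from \(\abs\Xi\le9\tau\). Next, \(\abs{\partial_wc[u]}\le12\tau\rho^{1/2}\norm u_2\) and \(\abs{\partial_w\Delta[u]}\le3\rho^{1/2}\norm u_2\), so \(\abs{\partial_w(c/\Delta)[u]}\le72\tau\rho^{-1/2}\norm u_2\). Since \(\abs{v(w)}\le\abs w\), the operator \(\partial_w\Xi\) has norm \(O(\tau)\) for both norms, independently of \(T\) and \(A_0\). We take \(\tau\) so small that this is at most \(\frac1{16}\). This gives (2).

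Let \(\abs\xi+\norm u_*\le1\). Then \(x(e)\), \(x(\xi)\), \(w\) and \(u\) are all \(O(\epsilon)\) in \(L^4\), while \(w\) and \(u\) are \(O(\epsilon^2)\) in \(L^2\). The function \(T(x)b(w)-x\) of two real variables has bounded first and second derivatives on \(\R\times[-1,1]\), and vanishes with its gradient at the origin. H\"older's inequality gives the remaining estimates for this part of \(Y\).

The derivatives of \(T(x)a(w)\) of order \(j=1,2\) are \(O((\abs x+\abs w)^{4-j})\). Thus the first two derivatives of \(c\) in the direction \((\xi,u)\) are \(O(\epsilon^4)\). The same is true of \(\Delta\), by Cauchy--Schwarz. So the scalars \(c/\Delta\) and \(\kappa\) are bounded together with their first two derivatives. They multiply \(v(w)\) and \(w\), which have \(\norm\cdot_*\le2\) and whose first two derivatives are \(O(\epsilon^2)\) in \(L^2\). The product rule finishes the proof.
\end{proof}

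\section{Resolvents of a string}
\label{sec:string}

The scales will be provided by the resolvents of a Stieltjes string \cite{KK}. Let \(\nu=\sum_{i=1}^n\nu_i\delta_i\), with all \(\nu_i>0\), be a measure on \([0,n+1]\). Primes denote derivatives in the variable \(t\) of this interval. For \(\theta>0\) and a measure \(\mu\), let \(G_\theta\mu\) be the solution of \(-u''+u\nu/\theta=\mu\) that vanishes at both endpoints. For a function \(h\) with values in a Euclidean space, put
\[
 R_\theta h=\theta^{-1}G_\theta(h\nu),\qquad [h]_\theta^2=\theta^{-1}\int\abs h^2\,d\nu .
\]

Let \(\mathcal P\) be the space of continuous functions that vanish at the endpoints and are affine between consecutive integers. Identify it with \(L^2(\nu)\), and define a positive self-adjoint operator \(\mathcal L\) by \(-h''=(\mathcal Lh)\nu\). On \(\mathcal P\) we have \(R_\theta=(1+\theta\mathcal L)^{-1}\), \(\int\abs{h'}^2dt=\langle\mathcal Lh,h\rangle\), and \(-G_\theta h''=h-R_\theta h\). Let \(\theta_k=16^{-k}\theta_0\). The sum \(\sum_k\theta_k\lambda(1+\theta_k\lambda)^{-2}\) is bounded uniformly in \(\lambda>0\). Hence the spectral theorem and Cauchy--Schwarz give, for \(\phi\in\mathcal P\) and arbitrary \(h_k\),
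\begin{gather}
\label{eq:square}
 \sum_k[G_{\theta_k}\phi'']_{\theta_k}^2\lesssim\int\abs{\phi'}^2dt
 =\int_0^\infty[G_\theta\phi'']_\theta^2\frac{d\theta}\theta,\\
\label{eq:synthesis}
 \int\Bigl\lvert\sum_k(R_{\theta_k}h_k)'\Bigr\rvert^2dt\lesssim\sum_k[h_k]_{\theta_k}^2 .
\end{gather}

Let \(p\) and \(q\) be positive solutions of \(u''=u\nu/\theta\) with \(p(0)=q(n+1)=0\). Put \(P=p'>0\) and \(Q=-q'>0\), and normalize so that \(Pq+pQ=1\). The kernel of \(G_\theta\) is \(g(s,t)=p(s\wedge t)q(s\vee t)\), and for noninteger \(t\),
\begin{equation}
\label{eq:kernel}
 R_\theta h(t)=q(t)\int_0^th\,dP+p(t)\int_t^{n+1}h\,\abs{dQ}.
\end{equation}
Thus \(R_\theta\) is positive and \(R_\theta1\le1\). Set \(\sigma_\theta=PQ\). If \(\norm h\le1\) for some norm on the values, then
\begin{equation}
\label{eq:Rsymbol}
 \norm{R_\theta h}\le1,\qquad\norm{(R_\theta h)'}\le2\sigma_\theta,\qquad
 \norm{(R_\theta h)''}\le2\nu/\theta .
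\end{equation}

Let \(m=1/\sigma_\theta=p/P+q/Q\), \(M(t)=\int_0^tp\,dP\), and \(\widetilde M(t)=\int_t^{n+1}q\,\abs{dQ}\). Differentiating the equation in \(\theta\) gives \((P\partial_\theta p-p\,\partial_\theta P)'=p^2\nu/\theta^2\), and similarly for \(q\). Therefore
\begin{equation}
\label{eq:m}
 m_1:=\theta\partial_\theta m=\frac M{P^2}+\frac{\widetilde M}{Q^2}\in(0,m].
\end{equation}
In particular \(\sigma_\theta\le\sigma_{\theta/16}\le16\sigma_\theta\).

A \emph{\(\theta\)-symbol} is a continuous function \(\eta\) with values in a Euclidean space, \(C^2\) between consecutive integers, such that
\[
 \abs\eta\le1,\qquad\abs{\eta'}\le\sigma_\theta,\qquad
 \abs{\eta''}\le\nu/\theta+\sigma_\theta^2\,dt\quad\text{as measures}.
\]
The next lemma allows us to insert a symbol at each scale in \eqref{eq:square}. No regularity of \(\nu\) is assumed.

\begin{lemma}[Paraproduct estimate]
\label{lem:para}
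For every real \(\phi\in\mathcal P\) there is a function \(\Lambda(\theta)\), depending measurably on \(\theta,\phi,\nu\), such that \([G_\theta(\eta\phi'')]_\theta\le\Lambda(\theta)\) for all \(\theta\)-symbols \(\eta\), and
\[
 \int_0^\infty\Lambda(\theta)^2\frac{d\theta}\theta\lesssim\int\abs{\phi'}^2dt .
\]
\end{lemma}

\begin{proof}
Put \(u=\phi-R_\theta\phi\), so that \(\phi''=u''-u\nu/\theta\), and write \(\sigma=\sigma_\theta\). Two integrations by parts give
\[
 G_\theta(\eta\phi'')(s)=-u(s)\eta(s)+\int u\,\bigl(2\,\partial_tg(s,t)\,\eta'\,dt+g(s,t)\,\eta''\bigr).
\]
Since \(qP\le1\) and \(pQ\le1\), we have \(g\sigma\le\abs{\partial_tg}\). The modulus of the last expression is thus at most \(\abs u+R_\theta\abs u+3J\), where
\[
 J(s)=p(s)\int_s^{n+1}\abs uQ\sigma\,dt+q(s)\int_0^s\abs uP\sigma\,dt .
\]
Take \(\Lambda=2[u]_\theta+3[J]_\theta\). By \eqref{eq:square}, it suffices to bound \(\int[J]_\theta^2\,d\theta/\theta\) by a multiple of \(\int[u]_\theta^2\,d\theta/\theta\).

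Muckenhoupt's theorem \cite{Mu} states that, for a measure \(dM\) and a weight \(W\) on \([a,b]\),
\[
 \int\Bigl(\int_s^bF\,dt\Bigr)^2dM(s)\le4\beta\int F^2W\,dt,\qquad
 \beta=\sup_tM([a,t])\int_t^bW^{-1}.
\]
We use it on \([1,n+1]\) with \(W=M/\sigma\). The ratio \(M/P\) is nondecreasing, since \(dM=p\,dP\) and \(M\le pP\). Hence
\[
 M(t)\int_t^{n+1}\frac\sigma M\le P(t)\int_t^{n+1}Q=P(t)q(t)\le1 .
\]
The resulting inequality and its dual are
\begin{gather}
\label{eq:Hardy1}
 \int\Bigl(\int_s^{n+1}F\,dt\Bigr)^2dM(s)\le4\int F^2\frac M\sigma\,dt,\\
\label{eq:Hardy2}
 \int_1^{n+1}\Bigl(\int_0^th\,dM\Bigr)^2\frac\sigma M\,dt\le4\int h^2\,dM .
\end{gather}
There are mirror images of both for \(\widetilde M\).

As \(dM=p^2\nu/\theta\), inequality \eqref{eq:Hardy1} bounds the square of \([\,\cdot\,]_\theta\) on the first term of \(J\) by \(4\int u^2\sigma^3MP^{-2}dt\). Together with its mirror image this gives
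\begin{equation}
\label{eq:J}
 [J]_\theta^2\le8\int u^2m^{-3}m_1\,dt .
\end{equation}
For fixed noninteger \(t\), use \(m\) as a variable in place of \(\theta\). We have \(u\to0\) as \(\theta\to0\), and \(\theta\partial_\theta u=R_\theta u\). The classical Hardy inequality \(\int u^2m^{-3}dm\le\int(du/dm)^2m^{-1}dm\) becomes
\begin{equation}
\label{eq:Hardy3}
 \int_0^\infty u^2m^{-3}m_1\frac{d\theta}\theta\le\int_0^\infty\frac{(R_\theta u)^2}{m\,m_1}\frac{d\theta}\theta .
\end{equation}
Finally, \(q^2/(m\,m_1)\le\sigma/M\) for \(t>1\), by \eqref{eq:m}. Apply \eqref{eq:Hardy2} with \(h=u/p\) to the first term of \eqref{eq:kernel}, and its mirror image to the second. We get
\[
 \int\frac{(R_\theta u)^2}{m\,m_1}\,dt\le16[u]_\theta^2 .
\]
Combining this with \eqref{eq:J} and \eqref{eq:Hardy3} proves the lemma.
\end{proof}

\section{Truncation along Lipschitz graphs}
\label{sec:curves}

We first truncate the slopes across an ordered family of curves, while changing the derivatives along the curves only slightly. Dots denote derivatives in \(s\).

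\begin{proposition}
\label{prop:ordered}
Let \(\gamma_0<\dots<\gamma_n\) be real functions and \(f_0,\dots,f_n\) be \(\R^N\)-valued functions, all continuous and piecewise \(C^1\) on a compact interval \(S\). Suppose that \(\abs{f_i-f_{i-1}}\le\gamma_i-\gamma_{i-1}\). Then there are continuous, piecewise \(C^1\) maps \(V_i:S\to\R^\Omega\) such that
\begin{gather*}
 \norm{V_i-V_{i-1}}_\infty\le\frac2\epsilon(\gamma_i-\gamma_{i-1}),\\
 \int_S\sum_i\norm{\dot V_i-\rad{\dot f_i}}_2^2\,ds\lesssim\epsilon^2\mathcal E,\qquad
 \mathcal E:=\int_S\sum_i\bigl(\dot\gamma_i^2+\abs{\dot f_i}^2\bigr)\,ds .
\end{gather*}
\end{proposition}

\begin{proof}
For each \(s\), consider the string with \(\nu_i=\gamma_i-\gamma_{i-1}\), and put \(e(i)=(f_i-f_{i-1})/\nu_i\in B\). Define \(\phi,\Phi\in\mathcal P\) by \(\phi''=\dot\nu\) and \(\Phi''=\partial_s(e\nu)\). On \((i,i+1)\), their derivatives are \(\dot\gamma_i\) and \(\dot f_i\) minus the respective means over \(i\). Thus \(\int_S\int(\abs{\phi'}^2+\abs{\Phi'}^2)\le\mathcal E\).

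We use the subscript \(k\) for \(\theta_k=16^{-k}\theta_0\), and put \(e_k=R_ke\). For all large \(\theta_0\), we have \(Y(e_0,0)=0\) for all \(s\) and \(t\). Let \(\Lambda\) be the function that Lemma~\ref{lem:para} associates with \(\phi\). Averaging over \(\theta_0\) in an interval \([\Theta,16\Theta]\), we can also arrange that \(\int_S\sum_k\Lambda_k^2\lesssim\mathcal E\).

\emph{The recursion.} The resolvent identity gives \(e_k=\frac1{16}e_{k+1}+\frac{15}{16}R_ke_{k+1}\). Starting from \(w_0=0\), define continuous functions \(w_k:[0,n+1]\to\C\) and \(Y_k=Y(e_k,w_k)\) by
\begin{equation}
\label{eq:recursion}
 w_{k+1}=w_k+Y_k-\tfrac1{16}Y_{k+1}-\tfrac{15}{16}R_kY_{k+1}.
\end{equation}
As a function of \(w_{k+1}\), the right side is \(\C\)-valued by Lemma~\ref{lem:invariance}. It is a contraction for \(\sup_t\norm\cdot_2\) by Lemma~\ref{lem:bounds}(2). So there is a unique solution. The implicit function theorem, applied first at the atoms and then at each \(t\), shows that it is continuous and piecewise \(C^1\) in \(s\), and smooth in \(t\) between consecutive integers. The functions \(y_k=w_k+Y_k\) satisfy
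\begin{equation}
\label{eq:y}
 y_0=0,\qquad y_{k+1}-y_k=\tfrac{15}{16}(Y_{k+1}-R_kY_{k+1}).
\end{equation}

\emph{Derivatives in \(t\).} Differentiate \eqref{eq:recursion}. The coefficient of \(w_{k+1}'\) is \(I+\frac1{16}\partial_wY\), and that of \(w_k'\) is \(I+\partial_wY\). The other terms, including \((R_kY_{k+1})'\), are estimated by \eqref{eq:Rsymbol} and Lemma~\ref{lem:bounds}(1). Hence
\[
 \norm{w_{k+1}'}_*\le\tfrac{240}{251}\norm{w_k'}_*+C\sigma_{k+1}.
\]
Since \(\sigma_k\) increases with \(k\), we get \(\norm{w_k'}_*\lesssim\sigma_k\). Differentiate again and use Lemma~\ref{lem:bounds}(3). At an atom, the jumps of the first derivatives obey the linear chain rule. We obtain, as measures,
\[
 \norm{w_{k+1}''}_2\le\tfrac{240}{251}\norm{w_k''}_2
 +C\epsilon^2\bigl(\nu/\theta_{k+1}+\sigma_{k+1}^2\,dt\bigr),
\]
and so \(\norm{w_k''}_2\lesssim\epsilon^2(\nu/\theta_k+\sigma_k^2dt)\). Since \(\sigma_{k+1}\le16\sigma_k\), both \(y_k\) and \(y_{k+1}\) are \(C\epsilon^2\) times \(\theta_k\)-symbols with values in \(L^2(\Omega)\). Also \(e_k/2\) is a \(\theta_k\)-symbol.

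\emph{Derivatives in \(s\).} Differentiating the equation that defines \(R_k\), and using \eqref{eq:y}, gives
\begin{align}
\label{eq:edot}
 \theta_k\dot e_k&=G_k\Phi''-G_k(e_k\phi''),\\
\label{eq:Rdot}
 \tfrac{15}{16}\theta_k\,\partial_s(R_kY_{k+1})
 &=\tfrac{15}{16}\theta_kR_k\dot Y_{k+1}+G_k\bigl((y_{k+1}-y_k)\phi''\bigr).
\end{align}
Let \(a_k=[\theta_k\dot e_k]_k\) and \(b_k=[\theta_k\dot w_k]_k\). By \eqref{eq:edot}, \eqref{eq:square} and Lemma~\ref{lem:para}, we have \(\int_S\sum_ka_k^2\lesssim\mathcal E\). The operator \(R_k\) is a contraction on \(L^2(\nu)\), and \([\theta_{k+1}h]_{k+1}=\frac14[\theta_kh]_k\). Differentiating \eqref{eq:recursion} in \(s\) therefore gives
\[
 b_{k+1}\le\tfrac14b_k+\tfrac5{16}b_{k+1}+C\epsilon^2(a_k+a_{k+1}+\Lambda_k).
\]
Thus \(\int_S\sum_kb_k^2\lesssim\epsilon^4\mathcal E\). By Lemma~\ref{lem:bounds}, the same bound holds with \([\theta_k\dot Y_k]_k\) in place of \(b_k\).

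\emph{The functions \(V_i\).} For a large integer \(l\), put
\[
 E=-\tfrac{15}{16}\sum_{k<l}\theta_k(R_kY_{k+1})',\qquad
 V_i=\rad{f_i+\theta_le_l'}+E/\epsilon ,
\]
where the step functions \(e_l'\) and \(E\) are evaluated on \((i,i+1)\). The jump of \(\theta_k(R_kh)'\) at \(i\) is \(\nu_i(R_kh-h)(i)\). So \eqref{eq:y} gives
\[
 V_i-V_{i-1}=\frac{\nu_i}\epsilon\bigl(x(e_l)+w_l+Y_l\bigr)(i),
\]
and the first assertion follows from Lemma~\ref{lem:bounds}(1).

Now use \eqref{eq:Rdot}, sum by parts, and apply \(G_k-G_{k+1}=15R_kG_{k+1}\). The result is
\[
 \dot E=-15\sum_{k<l}(R_kh_k)'-\bigl(G_l(y_l\phi'')\bigr)',\qquad
 h_k=\theta_{k+1}\dot Y_{k+1}+G_{k+1}(y_{k+1}\phi'').
\]
By \eqref{eq:synthesis}, the squared norm of the sum has integral \(O(\epsilon^4\mathcal E)\) in \(s\) and \(t\). The numbers \(\nu_i\) are bounded below on \(S\), and \(G_l(h\nu)=\theta_lR_lh\). Hence the last term of \(\dot E\) tends to zero uniformly as \(l\to\infty\), and so does \(\theta_l\dot e_l'\) by \eqref{eq:edot}. Both vanish if \(\mathcal E=0\). A large \(l\) gives the second assertion.
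\end{proof}

The next step is the only one in which the plane is essential: a finite family of graphs can be rearranged into an ordered one.

\begin{proposition}
\label{prop:graphs}
Let \(f:\R^2\to\R^N\) be smooth and \(1\)-Lipschitz. There are a Lipschitz map \(U:[-1,1]^2\to\R^\Omega\) and a bounded Borel function \(F\ge0\), vanishing off \([-1,1]^2\), such that
\[
 \norm{\nabla U}_\infty\lesssim1/\epsilon,\qquad\norm{\nabla(\rad f-U)}_2^2\le F
\]
almost everywhere on the square, and \(\int F(s,g(s))\,ds\lesssim\epsilon^2\) for every \(1\)-Lipschitz \(g:\R\to\R\).
\end{proposition}

\begin{proof}
Let \(1/h\) be a large integer and let \(\Gamma=\{(ih,jh)\in[-2,2]^2:i+j\text{ even}\}\). A \emph{path} joins the left and right sides of \([-2,2]^2\) by steps \((h,\pm h)\) in \(\Gamma\). Put \(\lambda=2/\epsilon\), and let \(\mathcal U\) be the compact convex set of \(3\lambda\)-Lipschitz maps \(U:\Gamma\to L^\infty(\Omega)\) with \(U(0)=0\). With \(r=\rad f-U\), the \emph{cost} of a path is \(h^{-1}\sum\norm{r(z)-r(z')}_2^2\), summed over its steps \(zz'\).

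We claim that, for any finite list of paths, some \(U\in\mathcal U\) has average cost \(O(\epsilon^2)\). Distinct steps do not cross in their interiors. Sorting the ordinates therefore gives paths \(\gamma_0\le\dots\le\gamma_n\) with the same steps, counted with multiplicity. Replace \(\gamma_i\) by \(\gamma_i+i\eta\) with a small \(\eta>0\), and apply Proposition~\ref{prop:ordered} to \(f_i(s)=f(s,\gamma_i(s))\).

We now use the classical truncation argument \cite{AF} along the curves. Call \((\omega,i,s)\) good if the average of \(\abs{\dot V_i(\cdot)(\omega)}\) over every interval containing \(s\) is at most \(\lambda\). Apply the \(L^2\) maximal inequality to \(\dot V_i-\rad{\dot f_i}\) and the \(L^4\) one to \(\rad{\dot f_i}\). The remaining triples then have normalized measure \(O(\lambda^{-2}\epsilon^2+\lambda^{-4})=O(\epsilon^4)\). For two good triples with the same \(\omega\),
\[
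 \abs{V_i(s)-V_j(s')}\le\lambda\abs{s-s'}+\lambda\abs{\gamma_i(s')-\gamma_j(s')}
 \le2\lambda\abs{s-s'}+\lambda\abs{\gamma_i(s)-\gamma_j(s')}.
\]
By McShane's theorem, for each \(\omega\) there is a \(3\lambda\)-Lipschitz function \(U\) on the plane with \(U(s,\gamma_i(s))=V_i(s)\) at the good triples. The derivatives in \(s\) agree at almost every good triple, and \(\frac d{ds}U(s,\gamma_i(s))=O(\lambda)\) elsewhere. Hence the mean square of \(\frac d{ds}r(s,\gamma_i(s))\) over all triples is \(O(\epsilon^2+\lambda^2\epsilon^4)=O(\epsilon^2)\). Apply Cauchy--Schwarz on each step, subtract \(U(0)\), and take \(\eta\) small. This proves the claim.

The cost is convex in \(U\). By the minimax theorem, a single \(U\in\mathcal U\) gives cost \(O(\epsilon^2)\) to every path. The steps cut the plane into square cells with diagonal sides. Extend \(U\) to the cells by bilinear interpolation. If \(h\) is small, the interpolant of \(f\) has gradient within \(\epsilon\) of \(\nabla f\). On each cell we then have
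\[
 \norm{\nabla r}_2^2\lesssim\epsilon^2+h^{-2}\sum\norm{r(z)-r(z')}_2^2,
\]
where the sum is over the four sides. Let \(F\) be this majorant on \([-1,1]^2\).

A \(1\)-Lipschitz \(g\) may be assumed to take values in \([-1,1]\). Rounding each point \((ih,g(ih))\) down to \(\Gamma\) produces a path. A bounded number of its vertical translates contain the sides of all cells that the graph meets over \([-1,1]\). This gives the integral estimate.
\end{proof}

\section{Sets of small width and the truncation theorem}
\label{sec:width}

Throughout this section \(f\) is smooth and \(1\)-Lipschitz, and \(u=\rad f\). Let \(\alpha>0\) be a small absolute constant, to be fixed in Lemma~\ref{lem:packing}, and put \(L=1/\alpha\). Squares are open with sides parallel to the axes, and \(\ell(Q)\) is the side length. Following Alberti, Cs\"ornyei and Preiss \cite{ACP}, for an open set \(E\) we put
\[
 \wid_1E=\sup\bigl\{\abs{\{s:(s,g(s))\in E\}}:g\text{ is }L\text{-Lipschitz}\bigr\}.
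\]
We define \(\wid_2\) by exchanging the coordinates. Both quantities are subadditive.

\begin{lemma}
\label{lem:local}
For every square \(Q\) and \(j\in\{1,2\}\) there are a Lipschitz map \(U_Q:Q\to\R^\Omega\) with \(\norm{\nabla U_Q}_\infty\lesssim_\alpha1/\epsilon\), and an open set \(E_Q\) with \(\wid_jE_Q\le\alpha^2\ell(Q)\), such that
\[
 H_Q=\mathbf 1_Q\bigl(1+\epsilon^{-1}\norm{\nabla(u-U_Q)}_2\bigr)
\]
satisfies \(\int_{Q'}H_Q^2\lesssim_\alpha\abs{Q'}\) for every square \(Q'\not\subset E_Q\).
\end{lemma}

\begin{proof}
We may assume \(Q=(-1,1)^2\) and \(j=1\). Apply Proposition~\ref{prop:graphs} to \(f(x_1,2Lx_2)/(2L)\) and undo the change of variables. We get \(U_Q\) and a majorant \(F\) of \(\norm{\nabla(u-U_Q)}_2^2\) whose integral along each \(2L\)-Lipschitz graph is \(\lesssim_\alpha\epsilon^2\). Let \(E_Q\) be the union of the squares on which the average of \(F\) exceeds \(K\epsilon^2\). Only its width needs to be estimated.

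Let \(g\) be \(L\)-Lipschitz. A compact subset of \(\{s:(s,g(s))\in E_Q\}\) is covered by the projections \(J\) of finitely many such squares that meet the graph. Select some of them so that the intervals \(5J\) are disjoint and the intervals \(15J\) still cover. Each selected square contains a horizontal segment \(J\times\{c\}\) on which \(\int F\ge K\epsilon^2\abs J\). Moreover \(\abs{g(s)-c}\le2L\abs J+L\dist(s,J)\). Cutting \(g\) at the levels \(c\pm2L\dist(s,J)\) thus makes it equal to \(c\) on \(J\) and leaves it unchanged off \(5J\). Doing this for all selected squares gives a \(2L\)-Lipschitz function. Hence \(K\sum\abs J\lesssim_\alpha1\), and we take \(K\) large in terms of \(\alpha\).
\end{proof}

We also need the width function of \cite{ACP}, whose construction we recall.

\begin{lemma}
\label{lem:widthfn}
For a bounded open set \(E\) there is a Lipschitz function \(\phi\) on \(\R^2\) such that \(0\le\phi\le\wid_1E\) and, almost everywhere, \(\mathbf 1_E\le\partial_1\phi\le1\) and \(\abs{\partial_2\phi}\le\alpha\).
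\end{lemma}

\begin{proof}
Let \(\phi(x)\) be the supremum of \(\abs{\{s\le x_1+t:(s,g(s))\in E\}}-t\) over \(t\ge0\) and \(L\)-Lipschitz \(g\) with \(g(x_1+t)=x_2\). By changing \(t\), or continuing \(g\) horizontally, we see that \(0\le\phi(x_1+h,x_2)-\phi(x)\le h\) for \(h>0\). The second inequality is an equality when the segment between the two points lies in \(E\). Continuing \(g\) with slope \(\pm L\) for a time \(\alpha h\) shows that \(\phi(x_1,x_2\pm h)\ge\phi(x)-\alpha h\).
\end{proof}

Let \(X\) be a finite-dimensional normed space and let \(v:\R^2\to X\) be smooth with compact support. Write \(\norm{\nabla v}=\norm{\partial_1v}_X+\norm{\partial_2v}_X\). We decompose \(v\) along a decreasing sequence of open sets \(O_k\). Take for \(O_0\) a square \(Q_0\) with \(\operatorname{supp}v\subset\frac12Q_0\).

Given \(O_k\), put \(d_k=\dist(\cdot,\R^2\setminus O_k)\) and choose a Whitney cover \(\mathcal W_k\) of \(O_k\). Thus the squares \(4Q\), \(Q\in\mathcal W_k\), lie in \(O_k\) and have bounded overlap, and \(d_k\approx\ell(Q)\) on \(4Q\). There is a smooth partition of unity \((\varphi_Q)\) on \(O_k\) with \(\operatorname{supp}\varphi_Q\subset Q\) and \(\abs{\nabla\varphi_Q}\lesssim1/\ell(Q)\). Apply Lemma~\ref{lem:local} to each \(Q\in\mathcal W_k\) with \(j=j_k\), where \(j_k\) alternates between \(1\) and \(2\). Put
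\[
 O_{k+1}=\bigcup_{Q\in\mathcal W_k}(E_Q\cap4Q).
\]
For \(x\in O_k\), the disc \(B(x,d_k(x)/2)\) meets a bounded number of the squares \(4Q\). Hence
\begin{equation}
\label{eq:thin}
 \wid_{j_k}\bigl(O_{k+1}\cap B(x,d_k(x)/2)\bigr)\lesssim\alpha^2d_k(x).
\end{equation}
For small \(\alpha\) this implies \(d_{k+1}\lesssim\alpha^2d_k\). Fubini's theorem gives \(\abs{O_{k+1}}\lesssim\alpha^2\abs{O_k}\).

Fix a smooth probability density \(\chi\) supported in the unit disc, and define
\[
 S_kv(x)=\int v\bigl(x+\alpha d_k(x)z\bigr)\chi(z)\,dz .
\]
For \(\abs z\le1\), the map \(x\mapsto x+\alpha d_k(x)z\) is bi-Lipschitz, is the identity off \(O_k\), and has Jacobian at least \(1-\alpha\). Consequently, for \(F\ge0\) and Lipschitz \(v\),
\begin{equation}
\label{eq:smoothing}
 \int_{O_k}S_kF\le(1+2\alpha)\int_{O_k}F,\qquad
 \norm{\partial_jS_kv-S_k\partial_jv}_X\le\alpha S_k\norm{\nabla v}\quad\text{on }O_k .
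\end{equation}
The first bound also holds for uniform averages over the discs \(B(x,\alpha d_k(x))\). For a large \(n\), put
\[
 v_{n+1}=v,\qquad v_k=S_kv_{k+1},\qquad m_k=\int_{O_k}\norm{\nabla v_{k+1}}\qquad(0\le k\le n).
\]
Then \(v_k=v\) off \(O_k\). For small \(\alpha\), all the \(v_k\) are supported in \(\frac34Q_0\).

\begin{lemma}[Packing]
\label{lem:packing}
If the absolute constant \(\alpha\) is small enough, then \(\sum_{k\le n}m_k\lesssim\int\norm{\nabla v}\).
\end{lemma}

\begin{proof}
Put \(a_k^j=\int_{O_k}\norm{\partial_jv_k}_X\) and \(b_k=\int_{O_k\setminus O_{k+1}}\norm{\nabla v}\). Then \(m_k=b_k+a_{k+1}^1+a_{k+1}^2\), and \eqref{eq:smoothing} gives
\begin{equation}
\label{eq:keep}
 a_k^j\le a_{k+1}^j+b_k+C\alpha m_k\qquad(j=1,2).
\end{equation}
We claim that
\begin{equation}
\label{eq:kill}
 a_k^j\le Cb_k+C\alpha m_k\qquad(j\ne j_k).
\end{equation}
Suppose \(j_k=1\). Fix \(x\in O_k\), let \(\chi_x\) be the kernel of \(S_k\) at \(x\), and let \(\phi\) be the width function of the set in \eqref{eq:thin}. Write \(w=v_{k+1}\). The identity \(\int\partial_1(\chi_x\phi)\,\partial_2w=\int\partial_2(\chi_x\phi)\,\partial_1w\) gives
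\[
 \int\chi_x\partial_2w=\int\chi_x(1-\partial_1\phi)\partial_2w+\int\chi_x\partial_2\phi\,\partial_1w
 +\int\phi\,(\partial_2\chi_x\partial_1w-\partial_1\chi_x\partial_2w).
\]
The first integrand on the right vanishes on \(O_{k+1}\). We have \(\abs{\partial_2\phi}\le\alpha\), \(\phi\lesssim\alpha^2d_k(x)\) and \(\abs{\nabla\chi_x}\lesssim(\alpha d_k(x))^{-3}\). So the other two terms are at most \(C\alpha\) times the average of \(\norm{\nabla w}\) over \(B(x,\alpha d_k(x))\). Integrating in \(x\) and using \eqref{eq:smoothing} proves \eqref{eq:kill}.

Since \(j_k\) alternates, \eqref{eq:keep} and \eqref{eq:kill} imply
\[
 a_k^1+a_k^2\le C(b_k+b_{k+1})+C\alpha(m_k+m_{k+1})\qquad(k<n).
\]
For \(k=n\) and \(k=n+1\), the left side is \(O(\int\norm{\nabla v})\). Also \(\sum_kb_k\le\int\norm{\nabla v}\). Summing gives \(\sum m_k\le C\int\norm{\nabla v}+C\alpha\sum m_k\), with \(C\) independent of \(\alpha\).
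\end{proof}

From now on \(\alpha\) is fixed, and constants may depend on it.

\begin{proof}[Proof of Theorem~\ref{thm:trunc}]
By mollification and the Arzel\`a--Ascoli theorem, we may assume that \(f\) is smooth. Write \(\nabla^\perp=(-\partial_2,\partial_1)\). Consider pairs of integrable fields \(\Phi,\Psi:\R^2\times\Omega\to\R^2\) such that \(\Psi-\Phi=\nabla^\perp v\) for some \(v\in C_c^\infty(\R^2;\R^\Omega)\). We shall prove that
\begin{equation}
\label{eq:dual}
 \Bigl\lvert\int\E\,\nabla u\cdot\Psi\Bigr\rvert\lesssim
 \mathcal N:=\int\bigl(\epsilon^{-1}\norm\Phi_1+\epsilon\norm\Psi_2\bigr).
\end{equation}

This suffices. By the Hahn--Banach theorem, the functional in \eqref{eq:dual} can be written as \(\int\E(\mathbf a\cdot\Phi+\mathbf b\cdot\Psi)\), where \(\norm{\mathbf a}_\infty\le C_0/\epsilon\) and \(\norm{\mathbf b}_2\le C_0\epsilon\) almost everywhere. Taking \(\Phi=\Psi\) gives \(\mathbf a+\mathbf b=\nabla u\). Taking \(\Psi=0\) shows that \(\mathbf a\) is curl-free, so \(\mathbf a=\nabla U\). This is the theorem for \(\lambda=C_0/\epsilon\), that is, for all \(\lambda\ge C_0\). For smaller \(\lambda\), take \(U=0\).

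Let \(X\) be \(\R^\Omega\) with the norm
\[
 \norm y_X=\inf\{\epsilon^{-1}\norm{y_1}_1+\epsilon\norm{y_2}_2:y=y_2-y_1\}.
\]
Then \(\int\norm{\nabla v}\lesssim\mathcal N\). The preceding construction gives
\begin{equation}
\label{eq:pieces}
 v=v_0+\sum_{k<n}\sum_{Q\in\mathcal W_k}\varphi_Q(v_{k+1}-v_k)+(v-v_n).
\end{equation}
For each term \(\zeta\), choose measurable fields with
\[
 \nabla^\perp\zeta=\Psi_\zeta-\Phi_\zeta,\qquad
 \epsilon^{-1}\norm{\Phi_\zeta}_1+\epsilon\norm{\Psi_\zeta}_2\le2\norm{\nabla\zeta}.
\]
If \(\zeta\) is supported in \(Q\), then \(\int\nabla U_Q\cdot\nabla^\perp\zeta=0\). Therefore
\begin{equation}
\label{eq:piece}
 \Bigl\lvert\int\E\,\nabla u\cdot\Psi_\zeta\Bigr\rvert
 =\Bigl\lvert\int\E\bigl(\nabla U_Q\cdot\Phi_\zeta+\nabla(u-U_Q)\cdot\Psi_\zeta\bigr)\Bigr\rvert
 \lesssim\int H_Q\norm{\nabla\zeta}.
\end{equation}
The width bound shows that \(Q\not\subset E_Q\), so \(\int H_Q^2\lesssim\ell(Q)^2\).

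For \(\zeta=v_0\), apply Lemma~\ref{lem:local} to \(Q_0\). Since \(\norm{\nabla v_0}\lesssim m_0/\ell(Q_0)^2\), the right side of \eqref{eq:piece} is \(O(m_0)\).

For \(Q\in\mathcal W_k\), \(k\le n\), put \(m_Q=\int_{2Q}\norm{\nabla v_{k+1}}\), so that \(\sum_{Q\in\mathcal W_k}m_Q\lesssim m_k\). The definition of \(S_k\) gives
\begin{equation}
\label{eq:onQ}
 \norm{\nabla v_k}\lesssim\frac{m_Q}{\ell(Q)^2}\ \text{ on }Q,\qquad
 \int_Q\norm{v_{k+1}-v_k}_X\lesssim\ell(Q)m_Q .
\end{equation}
By the Sobolev inequality on \(Q\), the scalar function \(\norm{v_{k+1}-v_k}_X\) has norm \(O(m_Q)\) in \(L^2(Q)\). Let \(k<n\) and \(\zeta=\varphi_Q(v_{k+1}-v_k)\). Cauchy--Schwarz now gives
\[
 \int H_Q\norm{\nabla\zeta}\lesssim m_Q+\int_QH_Q\norm{\nabla v_{k+1}} .
\]
Almost everywhere on \(Q\setminus O_{k+1}\) we have \(H_Q\lesssim1\), by Lebesgue's differentiation theorem. This part of the last integral is \(O(m_Q)\).

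Suppose that \(Q'\in\mathcal W_{k+1}\) meets \(Q\). Since \(d_{k+1}\le C\alpha^2d_k\), a fixed dilate of \(Q'\) lies in \(4Q\) and contains a point outside \(O_{k+1}\). That point is outside \(E_Q\). Hence \(\int_{Q'}H_Q\lesssim\ell(Q')^2\), and \eqref{eq:onQ} for \(Q'\) gives \(\int_{Q'}H_Q\norm{\nabla v_{k+1}}\lesssim m_{Q'}\). Each \(Q'\) meets a bounded number of the squares \(Q\in\mathcal W_k\). The terms of level \(k\) in \eqref{eq:pieces} thus contribute \(O(m_k+m_{k+1})\) to the right side of \eqref{eq:piece}. By Lemma~\ref{lem:packing}, their total is \(O(\mathcal N)\).

The last term has \(\int\norm{\nabla(v-v_n)}\lesssim\int_{O_n}\norm{\nabla v}\), which tends to zero as \(n\to\infty\). Take \(n\) so large that this is at most \(\epsilon\mathcal N\). Since \(\norm{\nabla u}_2\lesssim1\) and \(H_Q\ge1\) on \(Q\), we have shown that
\[
 \sum_\zeta\Bigl\lvert\int\E\,\nabla u\cdot\Psi_\zeta\Bigr\rvert+\sum_\zeta\int\norm{\nabla\zeta}\lesssim\mathcal N .
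\]
It remains to treat \(\Theta=\Psi-\sum_\zeta\Psi_\zeta=\Phi-\sum_\zeta\Phi_\zeta\). Its two expressions give \(\int(\epsilon^{-1}\norm\Theta_1+\epsilon\norm\Theta_2)\lesssim\mathcal N\). As \(\abs{\nabla u}\le\epsilon^{-1}+\epsilon\abs{\nabla u}^2\) and \(\norm{\nabla u}_4\lesssim1\), we get \(\int\E\abs{\nabla u\cdot\Theta}\lesssim\mathcal N\). This proves \eqref{eq:dual}.
\end{proof}

\section{Comparison with Hardy and Sobolev spaces}

\subsection{Hardy spaces}

The proofs of Grothendieck's theorem for the disc algebra in \cite{B84,K91,Pi} rest on outer functions or on the factorization of analytic functions. These allow one to handle an arbitrary weight. Gradients have no such multiplicative structure, and here the weight is absorbed by the string of Section~\ref{sec:string}. Theorem~\ref{thm:GT} is not a formal consequence of Bourgain's theorem by complementation, since Pe{\l}czy\'nski \cite{Pel} proved that \(C^1(\T^2)\) is not isomorphic to a complemented subspace of the disc algebra.

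\subsection{Sobolev and Lipschitz-free spaces}

The spaces \(C^1(\T^n)\) and \(\F(\R^n)\) have the Dunford--Pettis property, by Bourgain \cite{BDP} and Mason \cite{Mason} respectively. This excludes complemented copies of \(\ell^2\) but gives no estimate for \(\ell^2_n\). Corollary~\ref{cor:HS} gives the optimal estimate in two variables.

Bourgain \cite{B86} asked whether the dual of the Lipschitz functions on a square has finite cotype; see also \cite{ANN}. Cotype \(2\) enters here, through Proposition~\ref{prop:abstract}(3), as a step towards the bilinear inequality. It does not by itself imply Grothendieck's theorem, as Hilbert space shows.

Kazaniecki, Pakosz and Wojciechowski \cite{KPW} conjectured that an operator between Hilbert spaces which factors through \(W^{1,1}(\T^n)\) lies in a nontrivial Schatten class. This fails for \(n\ge4\) by \cite{Ph2}. Corollary~\ref{cor:HS} proves the strongest statement of this type for the quotient by \(W^{1,1}(\T^2)\). It does not decide the conjecture for \(W^{1,1}(\T^2)\) itself. We make no claim about more variables or derivatives of higher order.

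\section*{Use of Artificial Intelligence}

This article was written by an AI model. Its proofs have not been refereed or formally verified.

\end{document}
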